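# Sharp exponents for additive energy and critical fractal uncertainty on regular sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine asymptotically how the additive energy exponent of an Ahlfors–David regular set depends on its regularity constant $C$, in every dimension. We do the same for the fractal uncertainty exponent at the critical dimension. The previous general lower bounds were polynomially or quasipolynomially small in $C$. Both exponents turn out to be asymptotic to explicit multiples of $1/\log C$. The proof runs the Kane–Tao induction over digits instead of coordinates. It also proves Shao's conjecture on energy in discrete cubes.

## 1. The problem and the results

Let $0<\delta<d$, $C\ge1$ and $0<h<1$. A nonempty compact set $X\subset[-1,1]^d$, carrying a measure $\mu$, is *$(\delta,C,h)$-regular* if, for $h\le r\le1$,
$$\mu(B(x,r))\le Cr^\delta\quad(x\in\mathbb R^d),\qquad \mu(B(x,r))\ge C^{-1}r^\delta\quad(x\in X).$$
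Write $e(t)=e^{2\pi it}$, $X_h=X+B(0,h)$, and
$$\mathcal E(\mu,h)=\mu^4\{|x_1+x_2-x_3-x_4|\le h\},\qquad \mathcal F_hu(\xi)=h^{-d/2}\int e(-x\cdot\xi/h)u(x)\,dx.$$
Let $\beta_E(d,\delta,C)$ and $\beta_F(d,\delta,C)$ be the suprema of those $\beta$ for which, respectively,
$$\mathcal E(\mu,h)=O(h^{\delta+\beta}),\qquad \|1_{X_h}\mathcal F_h1_{Y_h}\|_{L^2\to L^2}=O(h^\beta),$$
uniformly in $h$ and in the regular sets involved.

Trivially $\beta_E\ge0$ and $\beta_F\ge\max(0,d/2-\delta)$. For large $C$, pieces of subspaces show that $\beta_E=0$ for integer $\delta$, and that $\beta_F(d,d/2,C)=0$ for even $d$. We determine these two quantities asymptotically in the remaining cases.

### Previous results

The following are the best results I know. I quote them from memory and could not search the literature.

* Dyatlov and Zahl [DZ] introduced these estimates to prove spectral gaps for hyperbolic manifolds. For $d=1$ they proved $\beta_E\ge\exp(-O_\delta(1+\log^{14}C))$, leaving the true dependence on $C$ open.
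* Cladek and Tao [CT] proved $\beta_E\ge c\min(\delta,1-\delta)C^{-25}$ for $d=1$. For $d\ge2$ and non-integer $\delta$ they proved $\beta_E\ge\exp(-O((1+\log C)^{O(1)}))$. They deduced bounds of the same size for $\beta_F(d,d/2,C)$ when $d$ is odd.
* For $d=1$, Bourgain and Dyatlov [BD] proved $\beta_F>0$, and Dyatlov and Jin [DJ2] proved $\beta_F(1,\frac12,C)\ge(5C)^{-640}$. The higher-dimensional uncertainty principles of Cohen and of Backus, Leng and Z. Tao use other geometric hypotheses and do not give logarithmic dependence.
* For the special class of Cantor sets in an integer base $M$, Dyatlov and Jin [DJ1] obtained exponents of order $1/\log M$ near $\delta=\frac12$. Cantor sets whose digits form a progression show that $\beta_E=O(1/\log C)$.

### New results

Throughout, $k=\lfloor\delta\rfloor$, $\theta=\delta-k$, and
$$\kappa=\log\frac{3\sqrt3}{4},\qquad w=\sqrt{1-4e^{-2}},\qquad a_*=\frac{\operatorname{artanh}w-w}{2}=0.0733\ldots$$

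**Theorem 1.** For every $d$ and every non-integer $\delta\in(0,d)$, as $C\to\infty$,
$$\beta_E(d,\delta,C)=(1+o(1))\,\frac{\kappa\,\theta(1-\theta)}{2\log C}.$$

**Theorem 2.** For every odd $d$, as $C\to\infty$,
$$\beta_F(d,d/2,C)=(1+o(1))\,\frac{a_*}{8\log C}.$$
Moreover, if $0\le\tau<\frac1{16}\log\frac e2$, there is $c>0$ such that $\beta_F(d,\delta,C)\ge c/\log C$ whenever $C$ is large and $d/2\le\delta\le d/2+\tau/\log C$.

Write $[N]=\{0,\dots,N-1\}$, $E(A,B)=\|1_A*1_B\|_2^2$ and $E(A)=E(A,A)$. Let $t_n$ be the least exponent such that $E(A)\le|A|^{t_n}$ for all $m$ and all $A\subset[n]^m$. Kane and Tao [KT] proved $t_2=\log_26$. Shao [S] proved
$$3-\frac{\kappa+o(1)}{\log n}\le t_n\le3-\frac c{\log n}$$
and conjectured that the lower bound is correct.

**Theorem 3.** $t_n=3-(\kappa+o(1))/\log n$.

Our proofs use compactness and give no rate for the $o(1)$ terms.

### Method

Kane and Tao replace a counting problem by a norm inequality for arbitrary functions. Slicing then reduces that inequality to a single coordinate.

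We treat base-$Q$ digits as coordinates, where $Q$ is a large fixed power of $C$. Because the inequality concerns arbitrary functions, each step loses only a constant independent of $C$, caused by carries. The one-digit inequality comes from a balance: each long direction of a progression saves one factor of Beckner's constant, while regularity limits how many points that direction can supply.

Freiman theory was applied to regular sets in [DZ], and to near-extremizers of the Young and Hausdorff–Young inequalities by Christ. Section 3 follows the pattern of concentration compactness. The constant $\kappa$ and the use of high-dimensional balls as examples appear in [S].

## 2. The main estimate and the quoted tools

Fix $2<q<\infty$, let $1/p+1/q=1$, and put
$$a=a_q=\frac12\Big(\frac{\log q}q-\frac{\log p}p\Big)>0.$$
For $f$ on $\mathbb Z^d$, let $\hat f(\xi)=\sum_x f(x)e(-x\cdot\xi)$, with norms taken on $\mathbb T^d$. Cubes are half-open and axis-parallel.

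Fix a non-integer $\delta\in(0,d)$. Call $A\subset\mathbb Z^d$ *$K$-thin* if, for all $1\le r\le R$, its intersection with any cube of side $R$ can be covered by at most $K(R/r)^\delta$ cubes of side $r$. Set
$$\varepsilon=\frac{a(1-\theta)}{\log K},\qquad \frac1s=\frac1p-\varepsilon.\tag{1}$$
We always take $K$ large enough that $p<s<2$.

**Theorem 4.** Let $\eta>0$, and let $K$ be sufficiently large in terms of $d,\delta,q,\eta$. For every $N$ and every $f$ supported on a $K$-thin subset of $[N]^d$,
$$\|\hat f\|_q\lesssim_{d,\delta,q,\eta}N^{(k+\eta)\varepsilon}\|f\|_s.$$

A *progression of rank $\rho$* is a set $x_0+\Phi(\Pi)$, where $\Pi=[N_1]\times\dots\times[N_\rho]$ and $\Phi:\mathbb Z^\rho\to\mathbb Z^d$ is linear. Rank zero means a point. The progression is *$t$-proper* if $\Phi$ is injective on the $t$-fold sumset of $\Pi$, and *proper* if it is $1$-proper.

We use these published results.

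* **Beckner [Be].** On $\mathbb R^\rho$, $\|\hat F\|_q\le e^{-a\rho}\|F\|_p$.
* **Paley [Z, Ch. XII].** If $f$ is supported on distinct points $x_1,x_2,\dots$, then $\|\hat f\|_q^q\lesssim_q\sum_jj^{q-2}|f(x_j)|^q$.
* **Balog–Szemerédi–Gowers [TV].** If $E(R)\ge\lambda|R|^3$, some $B\subset R$ has $|B|\gtrsim_\lambda|R|$ and $|B+B|\lesssim_\lambda|B|$.
* **Freiman's theorem, proper form [Bi; TV2].** If $B\subset\mathbb Z^d$ and $|B+B|\le L|B|$, then $B$ lies in a $t$-proper progression of rank $O_{L,t}(1)$ and size $O_{L,t}(|B|)$.
* **Ruzsa's triangle inequality [TV].** $|U-W||V|\le|U-V||V-W|$. In particular, $|B-B|\le|B+B|^2/|B|$.

## 3. An inverse theorem with sharp constants

In this section, objects depend on a suppressed index tending to infinity. Implied constants are independent of that index.

**Lemma 5.** Let $\Pi$ be an integer box of fixed dimension. Suppose that $\rho$ of its side lengths tend to infinity and the others are constant. If $|f|\lesssim|\Pi|^{-1/p}1_\Pi$, then
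$$\|\hat f\|_q\le e^{-a\rho}\|f\|_p+o(1).$$

*Proof.* Let $f_y$ be the boundedly many slices obtained by fixing the short coordinates. Hausdorff–Young in $y$ and Minkowski's inequality give $\|\hat f\|_q\le(\sum_y\|\hat f_y\|_q^p)^{1/p}$. So we may assume that $\rho\ge1$ and that all sides $N_1,\dots,N_\rho$ tend to infinity. We may also assume that both norms in the statement converge.

Put $V=|\Pi|$, $\mathbf N=\operatorname{diag}(N_i)$, $g=V^{1/p}f$ and $G=\hat g/V$. Then $g$ is bounded, and
$$\|\hat f\|_q^q=V\int|G|^q,\qquad V\int|G|^2\lesssim1.$$
The function $G$ is $O(1)$-Lipschitz for the metric $\max_iN_i\|\xi_i-\xi_i'\|_{\mathbb R/\mathbb Z}$.

Fix $\sigma>0$. By the Lipschitz and $L^2$ bounds, a maximal $1$-separated subset of $\{|G|\ge\sigma\}$ has $O_\sigma(1)$ points. Pass to a subsequence and group together points at bounded distance. We obtain points $\xi^1,\dots,\xi^J$ whose mutual distances tend to infinity, such that $\{|G|\ge\sigma\}$ lies within a fixed distance $R$ of them. Hence
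$$\|\hat f\|_q^q\le O(\sigma^{q-2})+\sum_j\int_{[-R,R]^\rho}|G(\xi^j+\mathbf N^{-1}\zeta)|^q\,d\zeta.\tag{2}$$

On $[0,1)^\rho$ define $\tilde g(x)=g(\lfloor\mathbf Nx\rfloor)$ and $e_j(x)=e(\xi^j\cdot\lfloor\mathbf Nx\rfloor)$. Along a subsequence there are weak-* limits in $L^\infty$,
$$\tilde g\,\overline{e_j}\rightharpoonup F_j,\qquad|\tilde g|^p\rightharpoonup W.$$
Then $G(\xi^j+\mathbf N^{-1}\zeta)\to\hat F_j(\zeta)$ boundedly, and $\int W=\lim\|f\|_p^p$.

Fix a cube $I\subset[0,1)^\rho$, equipped with normalized measure. Summing geometric series shows that the Gram matrix of the $e_j$ on $I$ tends to the identity. Thus the map $u\mapsto(\mathbb E_I\,u\overline{e_j})_j$ has norm $1+o(1)$ from $L^2$ to $\ell^2$. It has norm at most $1$ from $L^1$ to $\ell^\infty$. Applying Riesz–Thorin to $\tilde g$ and taking limits gives
$$\Big(\sum_j|\mathbb E_IF_j|^q\Big)^{p/q}\le\mathbb E_IW.$$
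By Lebesgue differentiation, $(\sum_j|F_j|^q)^{p/q}\le W$ almost everywhere. The inequalities of Beckner and Minkowski now give
$$\Big(\sum_j\|\hat F_j\|_q^q\Big)^{1/q}\le e^{-a\rho}\Big(\sum_j\|F_j\|_p^q\Big)^{1/q}\le e^{-a\rho}\Big(\int W\Big)^{1/p}.$$
Insert this in the limit of (2), and let $\sigma\to0$. ∎

**Proposition 6.** Let $f$ be a sequence of finitely supported functions on $\mathbb Z^d$ with $\|f\|_p\lesssim1$, and let $\sigma>0$. Along a subsequence there are fixed integers $J,\rho_1,\dots,\rho_J\ge0$, disjoint sets $B_j\subset\operatorname{supp}f$, and proper progressions $P_j$ of rank $\rho_j$, such that $|B_j|\asymp|B_j\cap P_j|\asymp|P_j|$ and
$$\|\hat f\|_q^q\le\sigma+\sum_{j=1}^J\big(e^{-a\rho_j}\|f1_{B_j}\|_p\big)^q.$$

*Proof.* First suppose that $|B|,|B'|\le m$, $|g|\le m^{-1/p}1_B$ and $|g'|\le m^{-1/p}1_{B'}$. The $L^1$, $L^2$ and $L^\infty$ norms of $\hat g\hat g'$ are at most
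$$m^{2/q-1},\qquad m^{2/q-1/2}\big(E(B,B')/m^3\big)^{1/2},\qquad m^{2/q},$$
respectively. Since $1<q/2<\infty$, interpolation gives $c=c(q)>0$ with
$$\|\hat g\hat g'\|_{q/2}\le\big(E(B,B')/m^3\big)^c.\tag{3}$$

*Step 1: extracting pieces.* Call a nonempty set $B\subset\operatorname{supp}f$ a *piece* if $|B+B|\lesssim|B|$ and $|f|\lesssim|B|^{-1/p}$ on $B$.

Order the support by decreasing $|f|$. Let the level $L_l$ consist of the points in positions $2^l,\dots,2^{l+1}-1$, and put $\alpha_l=2^{l/p}\max_{L_l}|f|$. Then $\sum_l\alpha_l^p\le2\|f\|_p^p\lesssim1$. By Paley's inequality, the restriction $f_0$ of $f$ to the levels with $\alpha_l\le\gamma$ satisfies
$$\|\hat f_0\|_q^q\lesssim\sum_{\alpha_l\le\gamma}\alpha_l^q\lesssim\gamma^{q-p}.$$

There are $O(\gamma^{-p})$ other levels. In each of them, as long as the remaining set has energy at least $\lambda2^{3l}$, use Balog–Szemerédi–Gowers to remove a piece of size $\gtrsim_\lambda2^l$. This stops after $O_\lambda(1)$ steps. By (3), what remains of that level contributes $O(\lambda^{c/2})$ to $\|\hat f\|_q$.

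Choose $\gamma$ small, then $\lambda$ small, and pass to a subsequence. We obtain a fixed number of disjoint pieces $B_j$ such that the functions $g_j=f1_{B_j}$ satisfy
$$\|\hat f\|_q^q\le\sigma/3+\Big\|\sum_j\hat g_j\Big\|_q^q.\tag{4}$$

*Step 2: merging pieces that interact.* Suppose that $\|\hat g_i\hat g_j\|_{q/2}\gtrsim1$ along a subsequence, for some $i\ne j$. Hausdorff–Young gives $\|\hat g_i\|_u\lesssim|B_i|^{1/q-1/u}$ for $u\ge2$. Apply Hölder with reciprocal exponents slightly above and below $1/q$, in both orders. This shows that $|B_i|\asymp|B_j|$.

Put $m=\max(|B_i|,|B_j|)$. By (3), $E(B_i,B_j)\gtrsim m^3$. Hence some set $S=B_i\cap(x-B_j)$ has $|S|\gtrsim m$. By Ruzsa's inequality,
$$|B_i+B_j||S|\le|B_i-S||S+B_j|\le|B_i-B_i||B_j-B_j|\lesssim m^2.$$
So $B_i\cup B_j$ is a piece, and we merge the two.

After finitely many mergers, $\|\hat g_i\hat g_j\|_{q/2}\to0$ for all $i\ne j$. The pointwise inequality
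$$\Big|\sum_j z_j\Big|^q\le\sum_j|z_j|^q+O_{J,q}\Big(\sum_{i\ne j}|z_iz_j||z_j|^{q-2}\Big)$$
and Hölder then give
$$\Big\|\sum_j\hat g_j\Big\|_q^q\le\sum_j\|\hat g_j\|_q^q+o(1).\tag{5}$$

*Step 3: lifting a piece to a box.* Fix a piece $B$, and write $m=|B|$ and $g=f1_B$. Choose a constant $H$ with $|g|\le Hm^{-1/p}$. Given $\sigma'>0$, choose a polynomial $\psi$ such that
$$\big||z|^{q-2}-\psi(|z|^2)\big|\le\sigma'\qquad(|z|\le H).$$
Put $t=1+\deg\psi$. Freiman's theorem places $B$ in a $t$-proper progression $x_0+\Phi(\Pi)$ of bounded rank, with $|\Pi|\asymp m$. Define $g^\sharp(v)=g(x_0+\Phi v)$ on $\Pi$, and $g^\sharp=0$ elsewhere.

Both $G=m^{-1/q}\hat g$ and $G=m^{-1/q}\widehat{g^\sharp}$ satisfy $|G|\le H$ and $m\int|G|^2\le H^2$. By $t$-properness, they have the same moments $\int|G|^{2i}$ for $1\le i\le t$. Therefore
$$\|\hat g\|_q^q\le\|\widehat{g^\sharp}\|_q^q+2H^2\sigma'.$$

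Pass to a subsequence on which the rank is fixed, $\rho$ sides tend to infinity, and the other sides are constant. Lemma 5 gives
$$\|\hat g\|_q^q\le(e^{-a\rho}\|g\|_p)^q+2H^2\sigma'+o(1).$$
The progression is a union of boundedly many translates of a proper progression of rank $\rho$. Let $P$ be the translate containing the most points of $B$. Then $|B|\asymp|B\cap P|\asymp|P|$.

Do this for every piece, choosing $\sigma'$ so that $2H^2\sigma'\le\sigma/(3J)$, and combine with (4) and (5). ∎

## 4. Thin subsets of progressions

**Lemma 7.** Let $P$ be a proper progression of rank $\rho$. If $B\subset P\cap[Q]^d$ is $K$-thin and $|B|\ge\gamma|P|$, then
$$|B|\lesssim_{d,\delta,\rho,\gamma}Q^kK^{\rho/(1-\theta)}.$$

*Proof.* We may assume $\rho\ge1$. Write $P=x_0+\Phi(\Pi)$, and define
$$\Gamma_r=\Big\{v\in\mathbb R^\rho:\sum_i\frac{v_i^2}{N_i^2}+\frac{|\Phi v|^2}{r^2}\le1\Big\},\qquad Z(r)=|\mathbb Z^\rho\cap\Gamma_r|.$$
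Covering $\lambda\Gamma_r$ by translates of $\frac12\Gamma_r$ and taking differences shows that
$$|\mathbb Z^\rho\cap\lambda\Gamma_r|\lesssim_\lambda Z(r).\tag{6}$$
In particular, $Z(r)\le Z(2r)\lesssim Z(r)$.

Let $\operatorname{cov}(r)$ be the least number of cubes of side $r$ covering $B$. By (6), each such cube contains $O(Z(r))$ points of $P$. Conversely, if points $v\in\Pi$ have $3r$-separated images, then the sets $v+(\mathbb Z^\rho\cap\Gamma_r)$ are disjoint and lie in a box with $3^\rho|P|$ points. Together these facts give
$$\operatorname{cov}(r)\asymp|B|/Z(r).$$
Using $\operatorname{cov}(1)=|B|$, $\operatorname{cov}(Q)=1$ and thinness, we get
$$|B|\asymp\frac{Z(Q)}{Z(1)},\qquad\frac{Z(R)}{Z(r)}\lesssim K(R/r)^\delta\quad(1\le r\le R).\tag{7}$$

The spaces $W_r=\operatorname{span}(\mathbb Z^\rho\cap\Gamma_r)$ increase with $r$. So $[1,Q]$ splits into a possibly empty interval on which $Z=1$, and at most $\rho$ intervals on which $W_r$ is a fixed nonzero space $W$.

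Consider one of the latter intervals. Since $\Gamma_r$ contains lattice vectors spanning $W$, the lattice $W\cap\mathbb Z^\rho$ has a fundamental domain inside $\rho\Gamma_r$. Normalize volume on $W$ so that this domain has volume one. By (6), $Z(r)\asymp\operatorname{vol}(W\cap\Gamma_r)$. Diagonalizing the two quadratic forms simultaneously on $W$ gives
$$Z(r)\asymp V(r):=c_W\prod_i\max(1,\lambda_i/r)^{-1},$$
where $c_W>0$ and $\lambda_i\ge0$ do not depend on $r$.

Thus $\log V$ is a concave, piecewise linear function of $\log r$ with *integer* slopes. Given $r\le R$ in the interval, choose $r'\in[r,R]$ so that the slope is at least $k+1$ on $(r,r')$ and at most $k$ on $(r',R)$. Put $x=r'/r$. By (7),
$$x^{k+1}\le V(r')/V(r)\lesssim Kx^{k+\theta}.$$
Hence $x\lesssim K^{1/(1-\theta)}$, and
$$\frac{Z(R)}{Z(r)}\lesssim Kx^\theta(R/r)^k\lesssim K^{1/(1-\theta)}(R/r)^k.$$
Multiply these bounds over the intervals. Crossing an endpoint costs a bounded factor, because $Z(2r)\lesssim Z(r)$. The first part of (7) finishes the proof. ∎

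## 5. The Kane–Tao induction

**Proposition 8 (one digit).** Fix $M\ge1$ and let $Q=\lceil K^M\rceil$. If $K$ is sufficiently large, every $f$ supported on a $4^dK$-thin subset of $[Q]^d$ satisfies
$$\|\hat f\|_q\le2Q^{k\varepsilon}\|f\|_s.$$

*Proof.* Otherwise take counterexamples with $K\to\infty$ and $\|f\|_s=1$. By Hölder and (1), $\|f\|_p\le Q^{d\varepsilon}\lesssim1$. Apply Proposition 6 with $\sigma=1$.

Lemma 7, applied to $B_j\cap P_j$, gives $|B_j|\lesssim Q^kK^{\rho_j/(1-\theta)}$. Since $\varepsilon\to0$ and $K^{\varepsilon/(1-\theta)}=e^a$,
$$e^{-a\rho_j}\|f1_{B_j}\|_p\le e^{-a\rho_j}|B_j|^\varepsilon\|f1_{B_j}\|_s\le(1+o(1))Q^{k\varepsilon}\|f1_{B_j}\|_s.$$
The $B_j$ are disjoint and $q\ge s$, so $\sum_j\|f1_{B_j}\|_s^q\le1$. Thus $\|\hat f\|_q^q\le1+(1+o(1))Q^{kq\varepsilon}$, a contradiction. ∎

**Proof of Theorem 4.** We use the standard sampling inequality. If $T$ is a trigonometric polynomial of degree less than $N$ in each variable, then for every $\zeta$,
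$$N^{-d}\sum_{v\in[N]^d}|T((v+\zeta)/N)|^q\le c_d^q\|T\|_q^q.\tag{8}$$
To see this, write $T$ as its convolution with a de la Vallée Poussin kernel, which is $O(\prod_iN(1+N\|\xi_i\|)^{-2})$, and apply Hölder.

Choose $M$ so that $e^{\eta aM(1-\theta)}\ge2c_d$, and take $K,Q$ as in Proposition 8. Put $S=2Q^{k\varepsilon}$. We claim that
$$\|\hat f\|_q\le(c_dS)^J\|f\|_s\tag{9}$$
whenever $f$ has $K$-thin support in $[Q^J]^d$. The case $J=0$ is trivial.

For $J\ge1$, put $N=Q^{J-1}$ and $f_y(z)=f(Ny+z)$ for $y\in[Q]^d$ and $z\in[N]^d$. Each slice $f_y$ has $K$-thin support.

The set of leading digits $\{y:f_y\ne0\}$ is $4^dK$-thin. Indeed, the support points with leading digit in a given cube of side $R$ are covered by $K(2R/r)^\delta$ cubes of side $rN$. The leading digits arising from each of these lie in $2^d$ cubes of side $r$.

Let $G(\xi,\zeta)=\sum_y\hat f_y(\xi)e(-y\cdot\zeta)$, so that $\hat f(\xi)=G(\xi,N\xi)$. By (8),
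$$\|\hat f\|_q^q=\int_{[0,1)^d}N^{-d}\sum_{v\in[N]^d}|G((v+\zeta)/N,\zeta)|^q\,d\zeta\le c_d^q\|G\|_{L^q(\mathbb T^{2d})}^q.$$
Now apply Proposition 8 in $\zeta$, then Minkowski's inequality, then the induction hypothesis:
$$\|G\|_q\le S\,\big\|\|\hat f_y(\xi)\|_{\ell^s_y}\big\|_{L^q_\xi}\le S\Big(\sum_y\|\hat f_y\|_q^s\Big)^{1/s}\le S(c_dS)^{J-1}\|f\|_s.\tag{10}$$
This proves (9).

By the choice of $M$, $c_dS\le Q^{(k+\eta)\varepsilon}$. For general $N$, choose $J$ with $N\le Q^J<QN$. Since $Q^\varepsilon$ is bounded, the theorem follows. ∎

## 6. Lower bounds in Theorems 1 and 2

Let $X$ be $(\delta,C,h)$-regular, and put
$$A=\{v\in\mathbb Z^d:h(v+[0,1)^d)\cap X_h\ne\emptyset\}.$$
For $h\le r\le R$, comparing the measures of disjoint balls shows that a $3r$-separated subset of $X$ in a ball of radius $R$ has $O_d(C^2(R/r)^\delta)$ points. Hence $A$ is $K$-thin with $K=c_d'C^2$. A translate of $A$ lies in $[N]^d$ with $N\asymp1/h$.

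In the rest of this section, implied constants may depend on $C$. We have $|A|\lesssim h^{-\delta}$ and $|X_h|\lesssim h^{d-\delta}$.

**Energy.** Take $q=4$, so that $4a=\kappa$. Each cube of side $h$ has measure $O(h^\delta)$. For each $v$, the equation $v_1+v_2-v_3-v_4=v$ has at most $\|\hat1_A\|_4^4$ solutions in $A$. Only $O_d(1)$ values of $v$ matter, so Theorem 4 gives
$$\mathcal E(\mu,h)\lesssim h^{4\delta}N^{4(k+\eta)\varepsilon}|A|^{3-4\varepsilon}\lesssim h^{\delta+4\varepsilon(\theta-\eta)}.$$
Thus $\beta_E\ge\kappa(1-\theta)(\theta-\eta)/\log(c_d'C^2)$ for large $C$. Since $\eta$ is arbitrary, this is the lower bound in Theorem 1.

**Uncertainty.** Now form $A$ from $Y$. For $u$ supported in $Y_h$ and $z\in[0,1)^d$, put $u_z(v)=h^{d/2}u(h(v+z))$. These functions are supported in $A$, and
$$\mathcal F_hu(\xi)=\int e(-z\cdot\xi)\hat u_z(\xi)\,dz,\qquad\int\|u_z\|_2^2\,dz=\|u\|_2^2.$$
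Since $X_h\subset[-2,2]^d$, Hölder and Theorem 4 give
$$\|\mathcal F_hu\|_{L^2(X_h)}\lesssim|X_h|^{1/2-1/q}N^{(k+\eta)\varepsilon}|A|^{1/s-1/2}\|u\|_2.$$
Therefore
$$\beta_F\ge\Big(\frac12-\frac1q\Big)(d-2\delta)+\varepsilon(\delta-k-\eta).\tag{11}$$

For $\delta=d/2$ with $d$ odd, choose $1/q=(1-w)/2$. Then $\log q=1+\operatorname{artanh}w$ and $\log p=1-\operatorname{artanh}w$, so $a_q=a_*$. Hence $\beta_F\ge(a_*-o(1))/(8\log C)$.

For the last assertion of Theorem 2, note that for large $C$ the set $A$ is also $K$-thin with the fixed exponent $d/2+\eta$. So (11) holds with $\varepsilon=a_q(\frac12-\eta)/\log K$, and
$$\beta_F\log C\ge-2\tau\Big(\frac12-\frac1q\Big)+\frac{a_q}2\Big(\frac12-\eta\Big)^2-o(1).$$
As $q\downarrow2$, we have $a_q/(\frac12-\frac1q)\to\log(e/2)$. The right side is therefore bounded below by a positive constant when $q$ is near $2$, $\eta$ is small and $C$ is large.

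## 7. Matching examples

**Lemma 9.** For every $\eta>0$ there are integers $m,\ell$ and a set $\Omega\subset\mathbb R^m$ of volume one, which is a finite union of cubes $\ell^{-1}(v+[0,1)^m)$ with $v\in\mathbb Z^m$, such that
$$\|1_\Omega*1_\Omega\|_2^2>e^{-(\kappa+\eta)m},\qquad\Big|\int_\Omega\int_\Omega e(-x\cdot y)\,dx\,dy\Big|>e^{-(a_*+\eta)m}.$$

*Proof.* By approximation in measure, it suffices to prove both inequalities for the centred ball $\mathbb B$ of volume one, with $m$ large.

Let $\omega_m$ be the volume of the ball of radius one. Two such balls with centres at most $2/\sqrt3$ apart share a cone of base radius $\sqrt{2/3}$ and height $1-1/\sqrt3$. Since $\omega_{m-1}\ge\omega_m/2$, this cone has volume $\gtrsim m^{-1}\omega_m(2/3)^{m/2}$. Squaring, integrating and rescaling gives
$$\|1_{\mathbb B}*1_{\mathbb B}\|_2^2\gtrsim m^{-2}(2/3)^m(2/\sqrt3)^m=m^{-2}e^{-\kappa m}.$$

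Let $\nu=m/2$ and let $R$ be the radius of $\mathbb B$, so that $(\pi R^2)^\nu=\Gamma(\nu+1)$. Then
$$\hat1_{\mathbb B}(y)=\Gamma(\nu+1)(2/z)^\nu J_\nu(z),\qquad z=2\pi R|y|.$$
On $\mathbb B$ we have $z\le z_0:=2\pi R^2$, and $z_0/\nu\to2/e<1$ by Stirling's formula. The function $z^{-\nu}J_\nu(z)$ decreases on $(0,\nu]$, because its derivative is $-z^{-\nu}J_{\nu+1}(z)<0$. Hence $\hat1_{\mathbb B}\ge J_\nu(z_0)$ on $\mathbb B$.

Debye's formula [W, §8.4] states that, locally uniformly in $\alpha>0$,
$$J_\nu(\nu\operatorname{sech}\alpha)\sim\frac{e^{-\nu(\alpha-\tanh\alpha)}}{\sqrt{2\pi\nu\tanh\alpha}}.$$
When $\operatorname{sech}\alpha=2/e$ we have $\tanh\alpha=w$. Thus $J_\nu(z_0)=e^{-(a_*+o(1))m}$. ∎

### The Cantor measure

Fix such an $\Omega$. Let $n$ be a large multiple of $\ell$, and put $D=n\Omega\cap\mathbb Z^m$ and $b=n^{1/\theta}$. Then $|D|=n^m$ and $n=o(b)$. By convergence of Riemann sums,
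$$\frac{E(D)}{n^{3m}}\ge e^{-(\kappa+\eta)m},\qquad\Big|n^{-2m}\sum_{u,v\in D}e(-u\cdot v/n^2)\Big|\ge e^{-(a_*+\eta)m}.\tag{12}$$

Choose digits $x_1,x_2,\dots$ in independent consecutive blocks of length $m$, each uniform on $D$. Let $\mu_0$ be the law of $\sum_i x_ib^{-i}$, and let $\Lambda\subset[-1,1]$ be its support. The following facts hold with constants independent of $n$.

* All digits are $O(n)$. So the cylinders obtained by fixing $j$ digits have diameter $o(b^{-j})$ and are $\frac12b^{-j}$-separated.
* Each such cylinder has mass $\asymp n^{-j}$, because $\Omega$ is a fixed union of grid cubes.
* Given the preceding digits, each admissible digit lies in a run of $n/\ell$ consecutive admissible digits.

Consequently, for $x\in\Lambda$ and $r=tb^{-j-1}$ with $1\le t\le b$,
$$\frac{\mu_0(B(x,r))}{r^\theta}\asymp\frac{\min(t,n)}{t^\theta}\in[1,n^{1-\theta}].$$
The upper bound holds for every $x\in\mathbb R$.

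Let $\mu$ be the product of $n^{-(1-\theta)/2}\mu_0$ with Lebesgue measure on $[0,1]^k$, regarded as a measure on
$$X=\Lambda\times[0,1]^k\times\{0\}^{d-k-1}.$$
It is $\delta$-regular at all scales up to $1$, with constant $O(n^{(1-\theta)/2})$. Given large $C$, we can therefore choose $n\asymp C^{2/(1-\theta)}$ so that this constant is at most $C$. Then
$$\log b=\frac{(2+o(1))\log C}{\theta(1-\theta)}.\tag{13}$$

### Completion of Theorem 1

Let $h=b^{-T}$, where $T$ is a multiple of $m$. If the first $T$ digits of four points of $\Lambda$ satisfy the additive equation digit by digit, then the points satisfy it to within $h/2$. By (12), this event has $\mu_0^4$-measure at least $n^{-T}e^{-(\kappa+\eta)T}$. The Lebesgue coordinates contribute a factor $\gtrsim h^k$. Since $n^{-T}=h^\theta$,
$$\mathcal E(\mu,h)\gtrsim_nh^{\delta+(\kappa+\eta)/\log b}.$$
Letting $T\to\infty$ gives $\beta_E\le(\kappa+\eta)/\log b$. Now use (13) and let $\eta\to0$. ∎

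### Completion of Theorem 2

Here $d=2k+1$, $\theta=\frac12$ and $b=n^2$. Construct $\Lambda'$ in the same way as $\Lambda$, after reversing the order of the coordinates of $\Omega$. Put $Y=\Lambda'\times\{0\}^k\times[0,1]^k$. We may take $X$ and $Y$ both to have regularity constant at most $C$.

With $h=b^{-T}$ as above, write $\mathcal N=\|1_{X_h}\mathcal F_h1_{Y_h}\|$. For $\mathbf x,\mathbf y\in D^{T/m}\subset\mathbb Z^T$, put
$$x=\sum_{i=1}^Tx_ib^{-i},\qquad y=\sum_{j=1}^Ty_jb^{j-T-1}.$$
For a small constant $c=c(d)>0$, the disjoint unions
$$U=\bigcup_{\mathbf x}[x,x+ch]\times[0,1]^k\times[0,ch]^k,\qquad U'=\bigcup_{\mathbf y}[y,y+ch]\times[0,ch]^k\times[0,1]^k$$
lie in $X_h$ and $Y_h$ respectively. Both have volume $c^{k+1}h^{d/2}$.

Let $\xi\in U$ and $\zeta\in U'$ be independent and uniform. By the definition of $\mathcal N$, all bounded functions $\phi,\psi$ satisfy
$$|\mathbb E\,e(-\xi\cdot\zeta/h)\phi(\xi)\psi(\zeta)|\lesssim_d\mathcal N\|\phi\|_\infty\|\psi\|_\infty.\tag{14}$$

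In the sum $xy/h=\sum_{i,j}x_iy_jb^{j-i-1}$, the terms with $j>i$ are integers. The suprema of the absolute values of the terms with $j<i$ sum to $O(Tn^2/b^2)=O(T/b)$. The difference $\xi\cdot\zeta/h-xy/h$ consists of $O(d)$ bounded products of a function of $\xi$ and a function of $\zeta$. Thus
$$\xi\cdot\zeta/h\equiv\mathbf x\cdot\mathbf y/b+\sum_l\phi_l(\xi)\psi_l(\zeta)\pmod1,\qquad\sum_l\|\phi_l\|_\infty\|\psi_l\|_\infty=O(1+T/b).$$
Expand $e(\sum_l\phi_l\psi_l)$ as a power series and apply (14) to each product. Together with (12), this gives
$$e^{-(a_*+\eta)T}\le|\mathbb E\,e(-\mathbf x\cdot\mathbf y/b)|\le e^{O(1+T/b)}\mathcal N.$$
Letting $T\to\infty$, we obtain
$$\beta_F\le\frac{a_*+\eta+O(1/b)}{\log b}.$$
By (13), $\log b=(8+o(1))\log C$. Let $\eta\to0$. ∎

## 8. Proof of Theorem 3

Only the upper bound is needed. Fix $0<\eta<1$, take $q=4$ and $a=\kappa/4$, and now set
$$\varepsilon=\frac{(1-\eta)a}{\log n},\qquad\frac1s=\frac34-\varepsilon.$$
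We claim that $\|\hat f\|_4\le\|f\|_s$ for all $f$ on $[n]$, once $n$ is large. The slicing step (10), which here involves no carries, extends this to every $[n]^m$. It follows that $t_n\le4/s=3-(1-\eta)\kappa/\log n$, as required.

Suppose the claim fails along a sequence $n\to\infty$, with $\|f\|_s=1<\|\hat f\|_4$. Every function $g$ supported on at most $n$ points satisfies
$$\|g\|_p\le e^{(1-\eta)a}\|g\|_s.\tag{15}$$
Apply Proposition 6 and put $x_j=\|f1_{B_j}\|_s$, so that $\sum_jx_j^2\le1$. Let $c_j=e^{-\eta a}$ if $\rho_j\ge1$. If $\rho_j=0$, then $|B_j|$ is bounded, and we let $c_j=|B_j|^\varepsilon=1+o(1)$. We obtain
$$1-\sigma\le\sum_jc_j^4x_j^4\le\max_jc_j^4x_j^2.$$
For small $\sigma$, some $j$ must therefore have $\rho_j=0$ and $x_j^2\ge1-\sigma-o(1)$. Applying (15) outside $B_j$ gives $\|f\|_p\le1+O(\sqrt\sigma)+o(1)$. Since $\sigma$ is arbitrary, $\|f\|_p\to1$ along a subsequence.

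We finish as in Shao's argument. The near-extremizer theorem of Fournier and Eisner–Tao [ET], specialized to $\mathbb Z$, says that $\|\hat f\|_4/\|f\|_{4/3}\to1$ implies $\|f\|_\infty/\|f\|_{4/3}\to1$. After translating and multiplying by a scalar, we may thus write $f=1_{\{0\}}+g$, with $g(0)=0$ and $\|g\|_s\to0$.

Now $\int\hat g=0$, and $\|\hat g\|_4\lesssim\|g\|_s$ by (15). Since $s\to4/3<2$, for large $n$ we have
$$\|\hat f\|_4^4\le1+O(\|g\|_s^2)\le1+\|g\|_s^s\le\|f\|_s^4.$$
This is a contradiction. ∎
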